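\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsthm,amssymb,amsmath,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Fp}{\bar{\mathbb F}_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fM}{\mathfrak M}
\newcommand{\bx}{\mathbf x}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dens}{\overline{dens}}

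\begin{document}

\title[Generalized Heegner cycles at a varying prime]{Generalized Heegner cycles and Bloch--Kato Selmer groups\\at a varying prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kolyvagin's method applies to a modular form of even weight $>2$ once the $p$-adic Abel--Jacobi image of a Heegner cycle is known to be non-zero. Existing results on this question fix $p$ and move the cycle. We fix the cycle and move $p$. For every ring class character of large $\ell$-power conductor we prove that, for all split primes $p$ outside a set whose upper density tends to $0$ as the conductor grows, the generalized Heegner class is non-zero, it spans the Bloch--Kato Selmer group, and the anticyclotomic $p$-adic $L$-function of Bertolini, Darmon and Prasanna is a unit. We also prove that every generalized Heegner cycle of large enough discriminant has non-zero $p$-adic Abel--Jacobi image for infinitely many $p$. No ordinariness, large image or injectivity hypothesis is needed.
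\end{abstract}

\maketitle

\section{Introduction}

Since the work of Nekov\'a\v{r} (\cite{Nek}) and Zhang (\cite{Zh}), Heegner cycles have been the main source of evidence for the Beilinson--Bloch--Kato conjecture for modular forms of weight $>2$ in rank one. Their $p$-adic theory was developed by Bertolini, Darmon and Prasanna (\cite{BDP}) and by Castella and Hsieh (\cite{CH}). Longo and Vigni (\cite{LV}) used them to describe Selmer groups over anticyclotomic $\Z_p$-extensions and proposed a main conjecture, a version of which has been proved, under arithmetic assumptions, by Longo, Pati and Vigni (\cite{LPV}). One feature of weight $2$ is missing from this theory. By the Mordell--Weil theorem, a non-torsion Heegner point has non-zero Kummer class for every $p$, so it controls all Selmer groups at once. In higher weight the substitute is the conjectural injectivity of $p$-adic Abel--Jacobi maps, and non-vanishing at one prime says nothing about any other.

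In this paper we prove, with no such conjecture, that a fixed Heegner cycle of large conductor controls the Selmer groups at most split primes.

Let $f=\sum a_mq^m$ be a normalized newform of weight $k=2r\geq4$ for $\Gamma_0(N)$, where $N\geq5$ as in \cite{BDP}, and let $F$ be its Hecke field. By a \emph{Heegner field} we mean an imaginary quadratic field $K$ of odd discriminant $-d_K<-3$ in which every prime dividing $N$ splits. We regard $\bar\Q$ as a subfield of $\C$. For a prime $\fP$ of $\bar\Q$ above $p$, let $V_\fP$ be the self-dual twist of the $\fP$-adic representation of $f$, with coefficients in $\bar\Q_p$. For all large $p$ that split in $K$, the Abel--Jacobi images of generalized Heegner cycles give classes (\cite[Section 4]{CH})
\[ z_{f,c}\in H^1(K[c],V_\fP),\qquad z_{f,\chi}\in H^1_f(K,V_\fP\otimes\chi). \]
Here $K[c]$ is the ring class field of conductor $c$ prime to $N$, and $\chi$ is a ring class character of conductor prime to $N$. The $z_{f,c}$ are the classes from which the Kolyvagin system of \cite{LV} is built. Let $K_\infty=\bigcup K_m$ be the anticyclotomic $\Z_p$-extension of $K$, with Galois group $\Gamma$, and let $\mathscr L_\fP(f,\chi)$ be the $\chi$-branch of the $p$-adic $L$-function of Bertolini, Darmon and Prasanna, an integral measure on $\Gamma$ (see \S\ref{BDP-subsec}). Finally, write $\dens$ for the upper natural density of a set of primes.

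Our main result is the following.

\begin{theorem} \label{main}
Let $K$ be a Heegner field, let $\ell\nmid2Nd_K$ be a prime and let $\varepsilon>0$. There is an integer $n_0$ with the following property. Let $\mathfrak X$ be any finite set of ring class characters of $K$ whose conductors have the form $\ell^n$ with $n\geq n_0$. Then, for all primes $p$ that split in $K$ and lie outside a set of upper density at most $\varepsilon$, for all $\fP\,|\,p$ and all $\chi\in\mathfrak X$:
\begin{enumerate}
\item $z_{f,\chi}\neq0$ and $H^1_f(K,V_\fP\otimes\chi)=\bar\Q_p\cdot z_{f,\chi}$;
\item $\mathscr L_\fP(f,\chi)$ is a unit, that is, its Iwasawa invariants $\lambda$ and $\mu$ vanish;
\item part $(1)$ holds for $\chi\xi$ for every finite order character $\xi$ of $\Gamma$, so that $H^1_f(K_m,V_\fP\otimes\chi)$ has dimension exactly $p^m$ for all $m\geq0$.
\end{enumerate}
\end{theorem}

The point is that $n_0$ does not depend on $p$. The root number of $L(f,\chi,s)$ is $-1$, so for these $\chi$ and $\fP$ we get
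\[ \dim H^1_f(K,V_\fP\otimes\chi)\leq\ord_{s=r}L(f,\chi,s), \]
with equality when the right-hand side is $1$. Thus the rank one case of the Bloch--Kato conjecture holds for all but finitely many $\chi$ of $\ell$-power conductor at a set of primes of positive lower density.

The second theorem is uniform in the field and in the conductor.

\begin{theorem} \label{second}
There are constants $C,\delta>0$, depending only on $f$, with the following property. For every Heegner field $K$ and every $c$ prime to $N$, the set of primes $p$ split in $K$ such that $z_{f,c}=0$ for some $\fP\,|\,p$ has upper density at most $C(c^2d_K)^{-\delta}$.
\end{theorem}

We expect the exceptional sets to have density zero (Conjecture \ref{conj}). We do not prove this, nor do we reach characters of small conductor or inert primes.

Our strategy is as follows. By \cite{BDP}, if the conclusion fails at $p$ then the values of $\theta^{p-1-r}f$ modulo $\fP$ at Heegner points satisfy a linear relation. We turn it into many relations of bounded length, by the use of Frobenius and of the genus subgroup that is familiar from Sinnott (\cite{Si}), Vatsal (\cite{Va}), Cornut (\cite{Co}) and Hida (\cite{Hi}). On the other hand, the Eichler integral of a cusp form has a Taylor series at each CM point whose coefficients are algebraic and independent of $p$. The relations force certain sums of these series to be, modulo $\fP$, expansions of a single algebraic expression of degree $O(p)$. Hence one determinant of Taylor coefficients is divisible by a high power of every exceptional prime in a long range, and its height limits their number.

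Determinants that lose rank modulo exceptional primes were recently used by Matsusaka (\cite{Ma}) for finite zeta values and by Bachmann (\cite{Ba}) to show that there are infinitely many non-Wieferich primes. Our argument rests on the same principle. In our case the gain is supplied by the size of a Galois orbit. We control the determinant with the theory of $G$-functions (\cite{An1}, \cite{An2}), a version in several variables of Shidlovskii's lemma (\cite{Sh}) and Edixhoven's method for special points (\cite{Ed}).

Finally, the closest earlier results are those of Howard (\cite{Ho}), Castella--Hsieh (\cite[Theorem 6.3]{CH}) and, above all, Burungale (\cite{Bu}). For a fixed $p$, under residual hypotheses, Burungale proves non-vanishing modulo $p$ for all but finitely many characters in an anticyclotomic $\Z_\ell$-family. The finite set depends on $p$, so these results do not exclude that each given class vanishes for almost all $p$. To our knowledge, Theorems \ref{main} and \ref{second} are the first general results that do.

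\section{Heegner points and modular forms modulo $p$}

In this section we reduce the theorems to statements about one modular function in characteristic $p$. Since only densities matter, we shall discard finitely many primes $p$ whenever convenient.

\subsection{Heegner points}

Let $K$ be a Heegner field and fix an ideal $\fN$ with $\cO_K/\fN\simeq\Z/N\Z$. For $c$ prime to $N$ put $\cO_c:=\Z+c\cO_K$ and $\cG_c:=\Pic(\cO_c)$. Ideals of $\cO_K$ prime to $c$ are viewed as invertible $\cO_c$-ideals. If $\sigma\in\cG_c$ is the class of the lattice $L$, let
\[ x_\sigma:=(\C/L,\fN^{-1}L/L)\in X_0(N)(K[c]). \]
The group $\Gal(\bar\Q/K)$ acts transitively on these points, by translations of $\sigma$.

\begin{lemma} \label{lattice}
Let $\fM$ be a multiple of $\fN$ that is prime to $c$ and such that $\cO_K/\fM$ is cyclic. For every $\sigma\in\cG_c$ there is a point $\tau_\sigma$ of the upper half-plane such that the following holds for all ideals $\mathfrak b$ with $\fN\mathfrak b\,|\,\fM$.
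\begin{enumerate}
\item The point $\mathrm N(\mathfrak b)\tau_\sigma$ represents $x_{\sigma[\mathfrak b]^{-1}}$.
\item Suppose that $c=\ell^n$ with $\ell\nmid2d_K$ and that $n\geq2w\geq2$. There is an isomorphism $b\mapsto\beta_{\sigma,b}$ from $\Z/\ell^w\Z$ onto $\ker(\cG_{\ell^n}\to\cG_{\ell^{n-w}})$ such that $\mathrm N(\mathfrak b)(\tau_\sigma+b/\ell^w)$ represents $x_{\sigma[\mathfrak b]^{-1}\beta_{\sigma,b}}$.
\end{enumerate}
\end{lemma}

\begin{proof} The group $\fM^{-1}\cO_KL/L$ is cyclic of order $c\,\mathrm N(\fM)$. After rescaling $L$ we may therefore write
\[ L=\Z\tau+\Z,\qquad\fM^{-1}\cO_KL=\Z\tau+(c\,\mathrm N(\fM))^{-1}\Z \]
with $\tau=\tau_\sigma$ in the upper half-plane. Lattices between these two are determined by their index, so $\mathfrak b^{-1}L=\Z\tau+\mathrm N(\mathfrak b)^{-1}\Z$, and likewise for $\fN\mathfrak b$. This proves (1).

In (2), translating $\tau$ by $b/\ell^w$ changes these lattices only at $\ell$. By Nakayama's lemma $\tau$ generates $L\otimes\Z_\ell$ over the local ring $\cO_c\otimes\Z_\ell$. Hence $\cO_K\otimes\Z_\ell=\Z_\ell+\Z_\ell\vartheta$ with $\vartheta=\ell^{-n}/\tau$. If $u_b:=1+b\ell^{n-w}\vartheta$ then
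\[ \Z_\ell(\tau+b/\ell^w)+\Z_\ell=\tau(\Z_\ell u_b+\Z_\ell\ell^n\vartheta)=u_b(L\otimes\Z_\ell). \]
Let $\beta_{\sigma,b}$ be the class of $u_b$. Since $u_bu_{b'}\equiv u_{b+b'}\pmod{\ell^n}$, the map $b\mapsto u_b$ is an isomorphism onto $(\cO_{\ell^{n-w}}\otimes\Z_\ell)^\times/(\cO_{\ell^n}\otimes\Z_\ell)^\times$, which is the kernel in question. \end{proof}

\subsection{Negative powers of the theta operator}

Let $M\geq5$ and let $p>k$ be a prime not dividing $M$. We use the model of $X_1(M)$ over $\Z[1/M]$ in which the cusp $\infty$ is rational, and write $\mathcal M_\kappa$ for the space of modular forms of weight $\kappa$ for $\Gamma_1(M)$ over $\Fp$. Let $A\in\mathcal M_{p-1}$ be the Hasse invariant, whose $q$-expansion is $1$. The \emph{filtration} of a form is the least weight in which its $q$-expansion occurs. Recall (\cite{Ka2}, \cite[\S4]{Gr}) that $\theta=q\,d/dq$ maps $\mathcal M_\kappa$ to $\mathcal M_{\kappa+p+1}$, and that it raises the filtration by exactly $p+1$ unless the filtration is divisible by $p$.

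For a cusp form $g=\sum c_mq^m\in\mathcal M_k$ and $0\leq i\leq r$ put
\[ g^{(i)}:=\theta^{p-1-i}g=\sum_{p\nmid m}m^{-i}c_mq^m. \]
This form has weight $k-2i+(p+1-i)(p-1)$. It is crucial for us that its filtration is only $O(p)$. This is where we use $k>2$.

\begin{lemma} \label{filtration}
For $0\leq i\leq r$ the series $g^{(i)}$ occurs in weight $k-2i+k(p-1)$.
\end{lemma}

\begin{proof} We may assume that these series are non-zero. Write the filtration of $g^{(i)}$ as $k-2i+b_i(p-1)$, so that $b_i\leq p+1-i$. The series $g-g^{(0)}=(T_pg)(q^p)$ is the $p$-th power of a form of weight $k$, hence $b_0\leq k$. Suppose that $b_i>k$ for some $i\geq1$. Then
\[ 0<b_i-k+2i\leq p+1-r<p, \]
so the filtration of $g^{(i)}$ is prime to $p$. As $\theta g^{(i)}=g^{(i-1)}$, we get $b_{i-1}=b_i+1>k$. Repeating the argument gives $b_0>k$, a contradiction. \end{proof}

In particular, $g^{(r)}$ is the $q$-expansion of a rational function on $X_1(M)_{\Fp}$ that is regular on the ordinary locus. We call this function $\Theta g$. If $g$ has algebraic coefficients and $x$ is an algebraic point with ordinary reduction at $\fP$, then $\Theta g(x)\in\Fp$ is defined by reducing $g$ and $x$ modulo $\fP$.

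The function $\Theta f$ lives on $X_0(N)$ and is defined over the residue field of $F$ at $\fP$. Suppose that $\pi(\tau)=d\tau+\beta$, with $d\geq1$ an integer and $\beta\in\Q$, induces a map $X_1(M)\to X_0(N)$. A comparison of $q$-expansions shows that, for almost all $p$,
\begin{equation} \label{equivariance}
\Theta(d^r\,f\circ\pi)=(\Theta f)\circ\pi.
\end{equation}

\subsection{Abel--Jacobi images and Selmer groups} \label{BDP-subsec}

Let $p$ split in $K$ and assume that $p\nmid c\,h_K\,k!\,N\varphi(N)$, where $h_K$ is the class number of $K$. For $\sigma\in\cG_c$ and a character $\chi$ of $\cG_c$ set
\[ H_\fP(\sigma):=\Theta f(x_\sigma),\qquad\mathcal L_\fP(\chi):=\sum_{\sigma\in\cG_c}\chi(\sigma)H_\fP(\sigma)\in\Fp. \]
Thus $H_\fP(\sigma)$ is the reduction of the value at $x_\sigma$ of the $p$-adic modular function $\theta^{-r}f^\flat$, where $f^\flat=\sum_{p\nmid m}a_mq^m$. Let $\chi$ have conductor $c$. We define $\mathscr L_\fP(f,\chi)$ by twisting the measure of \cite[Section 3]{CH}, and pushing it forward to $\Gamma$, so that the trivial character of $\Gamma$ corresponds to $\chi$. By construction, its value at the trivial character is a unit times $\sum_\sigma\chi(\sigma)^{\pm1}\theta^{-r}f^\flat(x_\sigma)$. The sign depends on the normalization of class field theory. It will play no role, as we treat $\chi$ and $\chi^{-1}$ together.

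\begin{theorem}[Bertolini--Darmon--Prasanna, Castella--Hsieh] \label{known}
Keep the assumptions above.
\begin{enumerate}
\item If $z_{f,c}=0$ then $H_\fP(\sigma)=0$ for all $\sigma\in\cG_c$.
\item If $\chi$ has conductor $c$ and $\mathcal L_\fP(\chi)\mathcal L_\fP(\chi^{-1})\neq0$ then the three conclusions of Theorem \ref{main} hold for $\chi$ and $\fP$.
\end{enumerate}
\end{theorem}

\begin{proof} Pair the Bloch--Kato logarithms at $\fP$ of the conjugates of $z_{f,c}$ with the differential of $f$. By \cite[Section 3]{BDP}, the resulting numbers are, up to a non-zero constant, the values at the points $x_\sigma$ of the middle component of the Coleman primitive of $f$. Moreover, $\theta^{-r}f^\flat(x_\sigma)$ is a fixed linear combination of the values of this component at $x_\sigma$ and at its first two translates under Frobenius. This gives (1).

In (2), the measure $\mathscr L_\fP(f,\chi)$ takes a unit value at the trivial character, so it is a unit and its value at every $\xi$ is non-zero. That value is a multiple of the logarithm of $z_{f,\chi\xi}$. For $\xi=1$ this follows from the formula just recalled (see also \cite[Theorem 5.13]{BDP}), and for $\xi\neq1$ it is \cite[Theorem 4.9]{CH}. Hence $z_{f,\chi\xi}\neq0$. By \cite[Theorem B]{CH}, which does not assume ordinariness, a non-zero $z_{f,\chi\xi}$ spans $H^1_f(K,V_\fP\otimes\chi\xi)$. The dimension over $K_m$ follows from Shapiro's lemma. \end{proof}

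\begin{lemma} \label{conjugates}
Let $E\supset F$ be a number field and let $\lambda_\gamma\in\cO_E$ for $\gamma\in\cG_c$. If $\sum_\gamma\lambda_\gamma H_\fP(\sigma\gamma)=0$ for all $\sigma$, then the same holds at every prime of $\bar\Q$ lying over the same prime of $EK$ as $\fP$.
\end{lemma}

\begin{proof} These primes are conjugate under $\Gal(\bar\Q/EK)$, which fixes $f$ and the $\lambda_\gamma$ and translates the points $x_\sigma$. \end{proof}

\section{The determinant argument}

The aim of this section is to show that a large set of tuples of CM points can satisfy relations among the functions $\Theta g$ only at a sparse set of primes.

\subsection{The criterion}

Fix integers $M\geq5$ and $\nu\geq1$, put $s:=3\nu$, and fix a number field $E$ and cusp forms
\[ g_{a,i}\in S_k(\Gamma_1(M))\qquad(1\leq a\leq\nu,\ 1\leq i\leq s) \]
with coefficients in $E$. Assume that $g_{1,1},\dots,g_{1,s}$ are linearly independent. In this section constants depend only on these data, unless a subscript says otherwise.

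Let $K$ be any imaginary quadratic field. Let $\Sigma\subset Y_1(M)^\nu$ be a non-empty finite set of points whose coordinates have CM by orders of $K$ with discriminants at most $\Delta$ in absolute value.

\begin{definition}
We write $\omega(\Sigma)$ for the least degree of a non-zero complex polynomial in $\nu$ variables that vanishes at $(j(x_1),\dots,j(x_\nu))$ for all $\bx=(x_1,\dots,x_\nu)\in\Sigma$. We write $\mathcal B(\Sigma)$ for the set of primes $p$ split in $K$ for which there is a prime $\mathfrak p\,|\,p$ of $EK$ such that
\begin{equation} \label{relations}
\sum_{a=1}^\nu\Theta g_{a,i}(x_a)=0\qquad(\bx\in\Sigma,\ 1\leq i\leq s)
\end{equation}
at every prime $\fP$ of $\bar\Q$ above $\mathfrak p$.
\end{definition}

\begin{theorem} \label{criterion}
There is a $\delta>0$ such that $\dens\mathcal B(\Sigma)\ll_\epsilon\Delta^\epsilon\,\omega(\Sigma)^{-\delta}$ for all $\epsilon>0$.
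\end{theorem}

The proof is given in \S\ref{criterion-proof}.

\subsection{Eichler integrals at CM points}

A prime will denote $d/dj$. Put $J:=\theta j=-E_4^2E_6/\eta^{24}$, so that $d/dj=J^{-1}\theta$ and $J^6=j^4(j-1728)^3\eta^{24}$. Then
\begin{equation} \label{V}
V:=\frac{J'}{J}=-\frac{\tau''}{\tau'}=\frac{E_2}{6J}+\frac2{3j}+\frac1{2(j-1728)}.
\end{equation}
The classical formula for the Schwarzian derivative of $\tau$ with respect to $j$ reads
\begin{equation} \label{riccati}
V'+\tfrac12V^2=S(j),\qquad S(j):=-\frac{j^2-1968j+2654208}{2j^2(j-1728)^2}.
\end{equation}

Let $x\in Y_1(M)$ be a CM point with $j(x)\neq0,1728$, represented by $\tau_0$. We expand functions at $x$ in the parameter $t:=j-j(x)$. Put
\[ w:=\frac{\tau-\tau_0}{\tau-\bar\tau_0},\qquad V_x:=-\frac{w''}{w'},\qquad W_x:=\frac w{w'}. \]
Since $w$ is a M\"obius transform of $\tau$, the function $V_x$ also satisfies \eqref{riccati}. Its value at $t=0$ is $V(\tau_0)-(2\pi J(\tau_0)\operatorname{Im}\tau_0)^{-1}$. In other words, $V_x(0)$ is given by \eqref{V} with $E_2$ replaced by $E_2^*=E_2-3/(\pi\operatorname{Im}\tau)$, and it is an algebraic number (\cite[Appendix I]{Mas}). Moreover,
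\begin{equation} \label{W}
W_x'=1+V_xW_x,\qquad W_x(0)=0.
\end{equation}
For $g\in S_k(\Gamma_1(M))$ with algebraic coefficients define
\begin{equation} \label{y}
y_{g,x}:=\int_0^t\frac g{J^r}\,W_x^{r-1}\,dt=(2\pi i)^r\int_{\tau_0}^\tau g(z)\bigg(\frac{(z-\tau_0)(z-\bar\tau_0)}{\tau_0-\bar\tau_0}\bigg)^{r-1}dz.
\end{equation}
As $g/J^r$ is a rational function on $X_1(M)_{\bar\Q}$, equations \eqref{riccati} and \eqref{W} show that the Taylor coefficients of $y_{g,x}$ all lie in one number field.

\begin{proposition} \label{congruence}
Put $\Psi:=A^k(E_4^2E_6)^r$, a form of weight $\kappa:=k(p-1)+14r$. For almost all $p$ and all $\fP\,|\,p$ there is a polynomial $\Pi_g(W)$ of degree at most $r$, with coefficients in $\Psi^{-1}\mathcal M_\kappa$ and independent of $x$, with the following property. For each $x$ as above and almost all $p$ that split in its CM field, the series $W_x$ and $y_{g,x}$ are $\fP$-integral modulo $t^p$ and
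\[ y_{g,x}\equiv\Pi_g(W_x)+(-1)^r(r-1)!\,\Theta g(x)\pmod{(\fP,t^p)}. \]
Here the coefficients of $\Pi_g$ are expanded at the reduction of $x$.
\end{proposition}

\begin{proof} We work modulo $\fP$. The $q$-series
\[ \phi_i:=g^{(i)}/J^{r-i}\quad(0\leq i\leq r),\qquad\psi:=(g-g^{(0)})/J^r \]
belong to $\Psi^{-1}\mathcal M_\kappa$ by Lemma \ref{filtration}, and $\phi_r=\Theta g$. Since $E_2\equiv E_{p+1}$, the $q$-series $V$ reduces to a rational function $\bar V$, given by \eqref{V} with $E_{p+1}/A$ in place of $E_2$. It satisfies \eqref{riccati}. Applying $J^{-1}\theta$ to $q$-expansions, we find
\begin{equation} \label{recursion}
\phi_i'=\phi_{i-1}-(r-i)\bar V\phi_i\quad(1\leq i\leq r),\qquad\psi'=-r\bar V\psi.
\end{equation}
Define
\[ \Pi_g(W):=\frac1r\,\psi W^r+\sum_{i=1}^r(-1)^{i-1}\frac{(r-1)!}{(r-i)!}\,\phi_iW^{r-i}. \]

For almost all split $p$, the reduction $\bar x$ of $x$ is an ordinary point with $j(\bar x)\neq0,1728$. Then $t$ is a local parameter at $\bar x$ and all the functions above are regular there. On an ordinary CM elliptic curve, the unit root subspace of de Rham cohomology is the complement of the Hodge line that is stable under the complex multiplications. Hence the value of the $p$-adic modular form $E_2$ at this curve is the algebraic value of $E_2^*$ (\cite[Chapter VIII]{Ka1}). This means that $\bar V(\bar x)\equiv V_x(0)$.

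Equations \eqref{riccati}, \eqref{W} and \eqref{y} determine the coefficients of $t^m$ for $m<p$ recursively, with no division by $p$. So $V_x$, $W_x$ and $y_{g,x}$ are integral modulo $t^p$, and $V_x\equiv\bar V\pmod{(\fP,t^p)}$. By \eqref{W} and \eqref{recursion}, modulo $(\fP,t^{p-1})$ we have
\[ (\phi_iW_x^{r-i})'\equiv\phi_{i-1}W_x^{r-i}+(r-i)\phi_iW_x^{r-i-1},\qquad(\psi W_x^r)'\equiv r\psi W_x^{r-1}. \]
The derivative of $\Pi_g(W_x)$ therefore telescopes to $(\psi+\phi_0)W_x^{r-1}\equiv y_{g,x}'$. It remains to compare constant terms: that of $y_{g,x}$ is $0$ and that of $\Pi_g(W_x)$ is $(-1)^{r-1}(r-1)!\,\phi_r(\bar x)$. \end{proof}

\subsection{Heights of Taylor coefficients} \label{heights-subsec}

Write $\hgt$ for the absolute logarithmic height. Sums over the places $v$ of a number field carry the usual weights, so that $\hgt(\alpha)=\sum_v\log\max(1,|\alpha|_v)$.

\begin{lemma} \label{CM-height}
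If $x$ has discriminant $-\Delta$ then $\hgt(j(x))+\hgt(V_x(0))\ll_\epsilon\Delta^\epsilon$.
\end{lemma}

\begin{proof} The number $j(x)$ is an algebraic integer, and its conjugate attached to a reduced form $(a,b,c)$ has logarithmic size $O(\sqrt\Delta/a)$. For a given $a\leq\sqrt\Delta$ there are $O_\epsilon\big(a^\epsilon\gcd(a,\Delta)^{1/2}\big)$ such forms. The total is $O_\epsilon(\Delta^{1/2+\epsilon})$, and Siegel's lower bound for the class number gives the estimate for $j(x)$.

By \eqref{V} and the formula for $J^6$, it remains to treat $e:=(E_2^{*6}/\eta^{24})(\tau_0)$. The point $\tau_0$ is fixed by an integer matrix $\alpha$ of trace $0$ and determinant $\Delta$. The holomorphic modular form $G:=\Delta\cdot(E_2^*-E_2^*|_2\alpha)$ takes the value $2\Delta E_2^*(\tau_0)$ at $\tau_0$. Its $\SL_2(\Z)$-translates have the form $\Delta E_2(\tau)-a^2E_2((a\tau+b)/d)$ with $ad=\Delta$, so their coefficients are algebraic integers. Hence $G^6/\eta^{24}$ is integral over $\Z[j]$, and $(2\Delta)^6e$ is an algebraic integer. The conjugates of $e$ are the values of $E_2^{*6}/\eta^{24}$ at the conjugate CM points (\cite[Appendix I]{Mas}), and this function is $O(1+|j|)$. Thus $\hgt(e)\ll\hgt(j(x))+\log\Delta$. \end{proof}

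We now recall some facts on $G$-operators (\cite[Chapters IV--VI]{An1}, \cite[Section 3]{An2}). Put $\partial:=d/dj$. Let $\mathcal D\in\bar\Q(j)[\partial]$ be monic of order $\mu$ and let $B\in\Z[j]$ be a non-zero polynomial that clears its denominators. Division by $\mathcal D$ on the right gives
\begin{equation} \label{division}
\frac{\partial^m}{m!}\equiv B^{-m}\sum_{e<\mu}A_{m,e}\,\partial^e,\qquad A_{m,e}\in\bar\Q[j].
\end{equation}
An induction on $m$ shows that $A_{m,e}$ has degree $O(m)$ and that all conjugates of its coefficients are at most $C^{m+1}$ in absolute value. One calls $\mathcal D$ a \emph{$G$-operator} if, in addition, the coefficients of the $A_{m,e}$ with $m\leq T$ have a common denominator $d_T\leq C^{T+1}$ for all $T$. By a theorem of the Chudnovskys, every $G$-function is annihilated by a $G$-operator. Products of $G$-operators are $G$-operators, so any finite set of $G$-functions is annihilated by a single one.

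The solutions of $u''=\frac12Su$ are, up to an algebraic factor, the periods of an elliptic curve with invariant $j$. At a fixed algebraic point other than $0$ and $1728$ they have a basis $u_1,u_2$ of $G$-functions. Consider at that point the function $1$ and the primitives, vanishing there, of the functions $\phi\,u_1^eu_2^{k-2-e}$. Here $0\leq e\leq k-2$ and $\phi$ runs over the branches of the algebraic functions $g_{a,i}/J^r$. These are finitely many $G$-functions, and we fix a $G$-operator $\mathcal D$ that annihilates them. Now $W_x$ is the product of the two solutions $(w')^{-1/2}$ and $w(w')^{-1/2}$. By analytic continuation,
\[ \mathcal Dy_{g_{a,i},x}=0\qquad\text{for all $a$, $i$ and $x$.} \]
We also fix $B$, and take it to be divisible by $j(j-1728)$.

\begin{lemma} \label{taylor-height}
Let $g$ be one of the $g_{a,i}$, let $x$ be a CM point of discriminant at most $\Delta$ in absolute value with $B(j(x))\neq0$, and write $y_{g,x}=\sum c_mt^m$. For every $T\geq1$ there are real numbers $\alpha_v,\beta_v\geq1$ such that $|c_m|_v\leq\alpha_v\beta_v^m$ for all $m\leq T$ and
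\[ \sum_v\log\alpha_v\ll_\epsilon T+\Delta^\epsilon,\qquad\sum_v\log\beta_v\ll_\epsilon\Delta^\epsilon. \]
\end{lemma}

\begin{proof} By \eqref{riccati}, \eqref{W} and \eqref{y}, the initial values $y_e:=\partial^ey_{g,x}(0)$ with $e<\mu$ are fixed polynomials in $V_x(0)$ and in the values at $x$ of fixed rational functions on $X_1(M)$. They have height $O_\epsilon(\Delta^\epsilon)$ by Lemma \ref{CM-height}. In view of \eqref{division}, we may take
\begin{align*}
\alpha_v&:=C_v\max(1,|d_T|_v^{-1})\max(1,|y_0|_v,\dots,|y_{\mu-1}|_v),\\
\beta_v&:=C_v\max(1,|j(x)|_v)^C\max(1,|B(j(x))|_v^{-1}),
\end{align*}
where $C$ is a large constant, $C_v=C$ for archimedean $v$ and $C_v=1$ otherwise. \end{proof}

\subsection{A zero estimate}

Removing from $\Sigma$ the points with $B(j(x_a))=0$ for some $a$ lowers $\omega(\Sigma)$ by at most $\nu\deg B$ and can only enlarge $\mathcal B(\Sigma)$. Theorem \ref{criterion} is trivial for bounded $\omega(\Sigma)$, so we assume from now on that $\Sigma$ has no such points. For $\bx\in\Sigma$ put $t_a:=j_a-j(x_a)$ and
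\[ Y_{i,\bx}:=\sum_{a=1}^\nu y_{g_{a,i},x_a}(t_a)\qquad(1\leq i\leq s). \]
For a polynomial $P\in\C[j_1,\dots,j_\nu,Y_1,\dots,Y_s]$, let $P_\bx$ be the series in $t_1,\dots,t_\nu$ obtained by substituting $Y_{i,\bx}$ for $Y_i$.

\begin{lemma} \label{independence}
If $P\neq0$ then $P_\bx\neq0$.
\end{lemma}

\begin{proof} By \eqref{y}, $P_\bx$ continues to a holomorphic function of $(\tau_1,\dots,\tau_\nu)$ on a product of upper half-planes. Fix such a point. Let $\mathcal V$ be the dual of the space of polynomials of degree at most $k-2$, and consider the Eichler--Shimura cocycles
\[ c_i:\Gamma_1(M)\longrightarrow\mathcal V,\qquad c_i(\gamma)(Q):=\int_{\tau_1}^{\gamma\tau_1}g_{1,i}(z)Q(z)\,dz. \]
Let $\mathbf G$ be the Zariski closure of the group of all $(c_1(\gamma),\dots,c_s(\gamma);\gamma)$ in $\mathcal V^s\rtimes\SL_2$. It surjects onto $\SL_2$, so $\mathbf G\cap\mathcal V^s$ is a subrepresentation of $\mathcal V^s$. If it were proper then, $\mathcal V$ being irreducible, a non-trivial linear combination of the $c_i$ would extend to an algebraic cocycle of $\SL_2$, hence would be a coboundary. This contradicts the injectivity of the Eichler--Shimura map, as the $g_{1,i}$ are linearly independent. Thus $\mathbf G=\mathcal V^s\rtimes\SL_2$.

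Replace $\tau_1$ by $\gamma\tau_1$ for varying $\gamma$. The $j_a$ do not change, while $(Y_{1,\bx},\dots,Y_{s,\bx})$ runs over a Zariski dense subset of $\C^s$. If $P_\bx=0$, it follows that $P$ vanishes identically in $Y_1,\dots,Y_s$ for all values of the $j_a$. \end{proof}

For integers $D\geq\rho\geq2$, let $\mathcal P(D,\rho)$ be the space of polynomials of degree less than $D$ in each $j_a$ and less than $\rho$ in each $Y_i$. Put $T:=\lfloor D/\rho\rfloor$.

\begin{proposition} \label{zero}
There is a constant $C_1$ with the following property. Suppose that $\omega(\Sigma)\geq\rho^{C_1}$ and that $D$ is large in terms of $\rho$ and $\Sigma$. If $P\in\mathcal P(D,\rho)$ and $P_\bx$ vanishes to order greater than $T$ for all $\bx\in\Sigma$, then $P=0$.
\end{proposition}

\begin{proof} Put $\mathcal K:=\C(j_1,\dots,j_\nu)$. Introduce variables $Z_{a,i,e}$, for $0\leq e<\mu$, standing for the derivatives $\partial^ey_{g_{a,i},x_a}$. Let $\mathcal N$ be the $\mathcal K$-vector space of polynomials of degree at most $s\rho$ in these variables, with its monomial basis. Its dimension $R$ is at most $(s\rho+1)^{\nu s\mu}$. The equation $\mathcal Dy=0$ in the variable $j_a$ extends $\partial_a:=\partial/\partial j_a$ to $\mathcal N$, and this defines an integrable connection. The operators $B(j_a)\partial_a$ preserve the vectors with polynomial coordinates and raise their degree by $O(1)$. For each $\bx\in\Sigma$, substitution gives a $\mathcal K$-linear map $\mathrm{ev}_\bx$ from $\mathcal N$ to meromorphic germs, which commutes with the $\partial_a$.

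Suppose that $P\neq0$, and view $P$ in $\mathcal N$ through $Y_i=\sum_aZ_{a,i,0}$. Let $\mathcal N_P$ be the span of all its derivatives. This space has a basis $P=v_1,\dots,v_m$ in which each vector is obtained from $P$ by fewer than $R$ of the operators $B(j_a)\partial_a$. Write
\[ v_1\wedge\dots\wedge v_m=Q\cdot\Omega, \]
where $Q$ is a non-zero polynomial and the coordinates of $\Omega\in\bigwedge^m\mathcal N$ are polynomials with no common factor. Then $\deg Q\leq R\nu D+O_\rho(1)$.

\smallskip
\noindent{\bf Claim.} The coordinates of $\Omega$ have degree $O_\rho(1)$.
\smallskip

Fix a polydisc on which no $B(j_a)$ vanishes. The coordinates of the horizontal sections of $\bigwedge^m\mathcal N$ on it span a finite-dimensional complex vector space $\mathcal U$, which does not depend on $P$ or $D$. The line $\mathcal K\Omega=\bigwedge^m\mathcal N_P$ is stable under the connection. Hence $\Omega$ is proportional, over the meromorphic functions, to a non-zero horizontal section $(u_I)$ with $u_I\in\mathcal U$. Fix a $\mathcal K$-basis of the $\mathcal K$-span of $\mathcal U$, and let $\lambda$ be a coordinate functional for this basis that does not kill all the $u_I$. Applying $\lambda$ to the identities $\Omega_Iu_{I'}=\Omega_{I'}u_I$ shows that $\Omega$ is proportional to $(\lambda(u_I))$. The entries of this vector lie in a fixed finite-dimensional space of rational functions. Clearing a fixed denominator proves the claim.

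Now contract with $\mathrm{ev}_\bx$. If $\Omega_\bx$ denotes the contraction of $\Omega$ then
\[ Q\cdot\Omega_\bx=\sum_{i=1}^m(-1)^{i-1}\mathrm{ev}_\bx(v_i)\;v_1\wedge\dots\wedge\widehat{v_i}\wedge\dots\wedge v_m. \]
The right-hand side vanishes to order greater than $T-R$. It is non-zero, because $\mathrm{ev}_\bx(v_1)=P_\bx\neq0$ by Lemma \ref{independence}. By the claim, $\Omega_\bx$ lies in a finite-dimensional space of holomorphic germs that does not depend on $P$ or $D$, so its order is $O_{\rho,\Sigma}(1)$. Therefore $Q$ has multiplicity at least $T-O_{\rho,\Sigma}(1)$ at the image in $\C^\nu$ of every point of $\Sigma$.

By the theorem of Waldschmidt and Skoda (\cite[\S7.5]{Wa}), a non-zero polynomial with multiplicity at least $T'$ at all these points has degree at least $T'\omega(\Sigma)/\nu$. For large $D$ we obtain $\omega(\Sigma)\leq2\nu^2R\rho$. This is less than $\rho^{C_1}$ for a suitable $C_1$, a contradiction. \end{proof}

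\subsection{Proof of Theorem \ref{criterion}} \label{criterion-proof}

Put $\rho:=\lfloor\omega(\Sigma)^{1/C_1}\rfloor$, which we may assume to be large, and let $D$ tend to infinity. Form the matrix whose rows are indexed by the $d:=D^\nu\rho^{3\nu}$ monomials $P$ in $\mathcal P(D,\rho)$ and whose columns are indexed by the pairs $(\bx,\mathbf t^{\mathbf m})$, where $\bx\in\Sigma$ and $\mathbf t^{\mathbf m}$ is a monomial of total degree at most $T$. The corresponding entry is the coefficient of $\mathbf t^{\mathbf m}$ in $P_\bx$. By Proposition \ref{zero}, the matrix has a non-zero minor $\Lambda$ of size $d$. The entries lie in a number field $E'\supset EK$ that does not depend on $D$.

We first bound $\hgt(\Lambda)$ from above. Fix a column, and let $\alpha_v$, $\beta_v$ be the maxima of the numbers in Lemma \ref{taylor-height} over the $\nu s$ series attached to its point $\bx$. Every entry of the column has $v$-adic absolute value at most
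\[ \alpha_v^{s\rho}\,\beta_v^T\,\prod_a\max(1,|j(x_a)|_v)^D, \]
multiplied by $2^{\nu D}(\nu T+\nu)^{s\rho}$ if $v$ is archimedean. Since $\rho T\leq D$, the sum over $v$ of the logarithms of these bounds is $O_\epsilon(\Delta^\epsilon D)$. Expanding the determinant, we get
\begin{equation} \label{upper}
\hgt(\Lambda)\ll_\epsilon d\,\Delta^\epsilon D+\log d!\ll_\epsilon d\,\Delta^\epsilon D.
\end{equation}

Now let $p>T$ belong to $\mathcal B(\Sigma)$, with $\mathfrak p$ as in the definition, and let $\fP\,|\,\mathfrak p$. After discarding a finite set of primes independent of $D$, we may assume that $p$ is unramified in $E'$ and that Proposition \ref{congruence} applies to all our series. Then the matrix is $\fP$-integral. By \eqref{relations}, the constants in Proposition \ref{congruence} cancel:
\[ Y_{i,\bx}\equiv\sum_{a=1}^\nu\Pi_{g_{a,i}}(W_{x_a})\pmod{(\fP,t_1^p,\dots,t_\nu^p)}. \]
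So the reduction of the row of $P$ is the image of the polynomial
\[ \widetilde P:=P\Big(j_1,\dots,j_\nu,\sum_a\Pi_{g_{a,1}}(W_a),\dots,\sum_a\Pi_{g_{a,s}}(W_a)\Big), \]
which does not involve $\bx$, under a linear map that does not depend on $P$. This map expands the coefficients at each $\bx$ and substitutes $W_{x_a}$ for $W_a$. The polynomial $\widetilde P$ has degree at most $rs\rho$ in each $W_a$, and its coefficients lie in the $\nu$-th tensor power of
\[ \Psi^{-s\rho}\eta^{-24D}\mathcal M_{s\rho\kappa+12D}. \]
Hence the rank of the matrix modulo $\fP$ is at most $\big(C_2\rho(\rho p+D)\big)^\nu$ for a constant $C_2$. As $\rho$ is large, this is at most $d/2$ when $p\leq X:=\rho D/(4C_2)$.

For such $p$, the minor $\Lambda$ is divisible by $p^{\lceil d/2\rceil}$ at every prime of $E'$ above $\mathfrak p$. These primes have total weight at least $1/[EK:\Q]$. Therefore
\[ \hgt(\Lambda)=\hgt(\Lambda^{-1})\geq\frac d{4[E:\Q]}\Bigg(\sum_{\substack{p\in\mathcal B(\Sigma)\\T<p\leq X}}\log p-O_\Sigma(1)\Bigg). \]
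We compare this with \eqref{upper} and add the primes $p\leq T$, which contribute $O(D)$. The result is
\[ \sum_{\substack{p\in\mathcal B(\Sigma)\\p\leq X}}\log p\ll_\epsilon\Delta^\epsilon D\ll\frac{\Delta^\epsilon}\rho\,X \]
for all large integers $D$. By the prime number theorem, $\dens\mathcal B(\Sigma)\ll_\epsilon\Delta^\epsilon/\rho$. This proves the theorem with $\delta=1/C_1$. \qed

\section{Heegner points of $\ell$-power conductor}

Here we show that the vanishing of $\mathcal L_\fP(\chi)$ leads to relations of the form \eqref{relations} on a set with large $\omega$. Fix $K$ and $\ell$ as in Theorem \ref{main} and an integer $e\geq1$. Constants may now depend on $f$, $K$, $\ell$ and $e$, and $n$ is large.

\subsection{Relations of bounded length}

Put
\[ G:=\cG_{\ell^n},\qquad h:=|\cG_\ell|,\qquad u:=[F:\Q]!\cdot\varphi(\ell h),\qquad t:=2h\ell^e,\qquad w:=\ord_\ell(t). \]
Let $\mathcal S_e$ be the set of primes $p\nmid\ell h$ with $\ord_\ell(p^u-1)\leq e$, and let $\cT$ be the $t$-torsion subgroup of $G$. The kernel $G^1$ of $G\to\cG_\ell$ is cyclic of order $\ell^{n-1}$. Hence
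\[ U:=\cT\cap G^1=\ker(G\to\cG_{\ell^{n-w}}),\qquad|\cT|\leq h\ell^w. \]
A character of conductor $\ell^n$ is faithful on $G^1$.

\begin{lemma} \label{frobenius}
Let $\chi$ have conductor $\ell^n$, and let $p\in\mathcal S_e$ be as in \S\ref{BDP-subsec}. If $\mathcal L_\fP(\chi)=0$ then
\begin{equation} \label{short}
\sum_{\gamma\in\cT}\chi(\gamma)H_\fP(\sigma\gamma)=0\qquad\text{for all $\sigma\in G$.}
\end{equation}
\end{lemma}

\begin{proof} The function $\Theta f$ is defined over $\mathbb F_{p^u}$. Since $p$ splits in $K$, a Frobenius element at $\fP$ translates the points $x_\sigma$. So there is a $\sigma_0\in G$ with $H_\fP(\sigma)^{p^u}=H_\fP(\sigma\sigma_0)$ for all $\sigma$. Raising $\mathcal L_\fP(\chi)=0$ to the power $p^u$ repeatedly, we find that $\mathcal L_\fP(\chi^{p^{ui}})=0$ for all $i\geq0$.

We have $p^u\equiv1\pmod{\ell h}$, and the closed subgroup of $\Z_\ell^\times$ generated by $p^u$ contains $1+\ell^e\Z_\ell$. Hence every integer $1+at$ is a power of $p^u$ modulo $|G|=h\ell^{n-1}$, and $\mathcal L_\fP(\chi\cdot\chi^{at})=0$ for all $a$. As $\gamma^t\in G^1$ for all $\gamma\in G$, the kernel of $\chi^t$ is $\cT$. Thus the $\chi^{at}$ are all the characters of $G/\cT$. This group has order prime to $p$, and Fourier inversion gives \eqref{short}. \end{proof}

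\subsection{Isogenies and degrees}

For $d\,|\,d_K$ let $\mathfrak d_d$ be the ideal of $\cO_K$ of norm $d$. Its class has order at most $2$, so it lies in $\cT$. Let $\cT_0$ be the subgroup generated by $U$ and these classes. Choose representatives $\gamma_1,\dots,\gamma_\nu$ of $\cT/\cT_0$; their number $\nu$ is bounded.

\begin{lemma} \label{isogeny}
If $\gamma\in\cT$ contains an invertible ideal $\mathfrak a\subset\cO_{\ell^n}$ of norm less than $\ell^{n/t}$, then $\gamma\in\cT_0$.
\end{lemma}

\begin{proof} The ideal $\mathfrak a^t$ has a generator of norm less than $\ell^n$. An element of $\cO_{\ell^n}$ outside $\Z$ has norm at least $\ell^{2n}d_K/4$, so the generator is a rational integer. The prime-to-$\ell$ part of $\mathfrak a$ is then stable under complex conjugation, hence is an integer multiple of some $\mathfrak d_d$.

At $\ell$, write a generator of $\mathfrak a$ as $a+\ell^n\beta$ with $a\in\Z_\ell$ and $\beta\in\cO_K\otimes\Z_\ell$. The bound on the norm forces $\ord_\ell(a)<n$. So this generator lies in $a(1+\ell\cO_K\otimes\Z_\ell)$ and its class lies in $G^1$. Therefore $\gamma[\mathfrak d_d]^{-1}\in\cT\cap G^1=U$. \end{proof}

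\begin{proposition} \label{degree}
There is a $\delta>0$ such that every non-zero polynomial vanishing on
\[ \Sigma_0:=\big\{\big(j(x_{\sigma\gamma_1}),\dots,j(x_{\sigma\gamma_\nu})\big):\sigma\in G\big\}\subset\C^\nu \]
has degree $\gg\ell^{\delta n}$.
\end{proposition}

\begin{proof} We follow Edixhoven's method and keep track of degrees. The degree of a closed subset of $\C^\nu$ will mean the sum of the degrees of its components. For a prime $l$ let $T_l$ be the correspondence on $\C^\nu$ that acts as the $l$-th Hecke correspondence on each coordinate. We use \cite[Theorem 4.1]{Ed} in the following form. If $Y\subset\C^\nu$ is equidimensional, each of its components contains a CM point, and $Y\subset T_lY$ for a prime $l>\max(3,\deg Y)$, then the components of $Y$ are special.

The set $\Sigma_0$ is one orbit of $\Gal(\bar\Q/K)$. Let $D$ be the least degree of a non-zero polynomial vanishing on it. Then $\Sigma_0$ lies on a hypersurface $Y$ of degree at most $D$ that is defined and irreducible over $K$. Each geometric component of $Y$ meets $\Sigma_0$. Choose a prime $l$ that splits in $K$, with $\max(3,\ell,\deg Y)<l\ll\deg Y$. Translation by a prime ideal above $l$ shows that $\Sigma_0\subset T_l\Sigma_0$.

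If $Y\not\subset T_lY$, replace $Y$ by a $K$-irreducible component of $Y\cap T_lY$ that contains $\Sigma_0$. The dimension drops. Since the $l$-th modular polynomial has degree $2l$, B\'ezout's inequality bounds the new degree by $(2l)^\nu(\deg Y)^2\ll(\deg Y)^{\nu+2}$. Repeat this step, with a new $l$ each time. In dimension $0$ we have $Y=\Sigma_0\subset T_lY$, so the process stops. It yields a $K$-irreducible $Y$ with $\Sigma_0\subset Y\neq\C^\nu$, with special components, and with $\deg Y\ll D^C$ for a constant $C$.

On a proper special subvariety, either a coordinate is constant or the projection to two coordinates $a\neq b$ is the image of a modular curve $Y_0(m)$. In the first case $Y$ has at least $|G|\geq\ell^{n-1}$ components, because the constant has $|G|$ conjugates over $K$. In the second case $\deg Y\geq m$, and there is an isogeny of degree $m$ between the curves underlying $x_{\sigma\gamma_a}$ and $x_{\sigma\gamma_b}$ for some $\sigma$. Then $\gamma_a\gamma_b^{-1}$, which is not in $\cT_0$, contains an invertible integral ideal of norm $m$. By Lemma \ref{isogeny}, $m\geq\ell^{n/t}$. In both cases $D^C\gg\ell^{n/t}$. \end{proof}

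\subsection{The exceptional primes}

Let $\mathcal E_n$ be the set of primes $p$, as in \S\ref{BDP-subsec}, such that $\mathcal L_\fP(\chi)=0$ for some $\fP\,|\,p$ and some $\chi$ of conductor $\ell^n$.

\begin{theorem} \label{tower}
There is a $\delta>0$ such that $\dens(\mathcal E_n\cap\mathcal S_e)\ll\ell^{-\delta n}$.
\end{theorem}

\begin{proof} Relation \eqref{short} depends only on $\chi|_\cT$, for which there are boundedly many possibilities. By Lemma \ref{frobenius}, it is enough to fix $\chi$ and bound the density of the primes $p$ such that \eqref{short} holds at some $\fP\,|\,p$.

Fix a prime $v\nmid Nd_K$ that splits in $K$ and satisfies $v\equiv1\pmod{\ell^w}$, and a prime ideal $\mathfrak v$ above it. Put
\[ s:=3\nu,\qquad\fM:=\fN\,\mathfrak d_{d_K}\mathfrak v^s,\qquad M:=Nd_Kv^s\ell^{2w},\qquad E:=F(\mu_t). \]
For $\lambda\in(\Z/\ell^w\Z)^\times$ define
\[ f_\lambda(\tau):=\sum_{d\mid d_K}\ \sum_{b\bmod\ell^w}\chi(\mathfrak d_d)\exp(-2\pi i\lambda b/\ell^w)\,d^rf\big(d(\tau+b/\ell^w)\big)=\ell^w\sum_{d\mid d_K}\ \sum_{dm\equiv\lambda}\chi(\mathfrak d_d)\,d^ra_mq^{dm}, \]
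where the congruence is modulo $\ell^w$.

We claim that $f_\lambda\neq0$. Take a residual representation of $f$ in a characteristic other than $2$ and $\ell$. It is unramified at $\ell$, so its splitting field is linearly disjoint from $\Q(\mu_{\ell^w})$. By Chebotarev's theorem there is a prime $m\nmid Nd_K$, congruent to $\lambda$, at which Frobenius acts trivially on it. Then $a_m$ reduces to $2$, so the coefficient $\ell^wa_m$ of $q^m$ in $f_\lambda$ is non-zero. It follows that the forms
\[ f_{\lambda,i}(\tau):=v^{ir}f_\lambda(v^i\tau)\in S_k(\Gamma_1(M))\qquad(1\leq i\leq s) \]
have distinct orders at infinity, hence are linearly independent.

Let $\tau_\sigma$ and $\beta_{\sigma,b}$ be as in Lemma \ref{lattice}. Since $\chi$ is faithful on $U$, there is a unit $\lambda(\sigma)$ modulo $\ell^w$ with $\chi(\beta_{\sigma,b})=\exp(-2\pi i\lambda(\sigma)b/\ell^w)$. By Lemma \ref{lattice}, equation \eqref{equivariance} and the congruence $v\equiv1\pmod{\ell^w}$,
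\[ \Theta f_{\lambda(\sigma),i}(\tau_\sigma)=\sum_{d,b}\chi\big([\mathfrak d_d]\beta_{\sigma,b}\big)H_\fP\big(\sigma[\mathfrak v]^{-i}[\mathfrak d_d]\beta_{\sigma,b}\big)=m_0\sum_{\gamma\in\cT_0}\chi(\gamma)H_\fP\big(\sigma[\mathfrak v]^{-i}\gamma\big). \]
Here $m_0$ is the number of ways of writing a given element of $\cT_0$ as $[\mathfrak d_d]\beta$ with $\beta\in U$. Therefore \eqref{short}, applied to $\sigma[\mathfrak v]^{-i}$, gives
\begin{equation} \label{final}
\sum_{a=1}^\nu\chi(\gamma_a)\,\Theta f_{\lambda(\sigma\gamma_a),i}(\tau_{\sigma\gamma_a})=0\qquad(\sigma\in G,\ 1\leq i\leq s).
\end{equation}
By Lemma \ref{conjugates}, this holds at all primes of $\bar\Q$ above one prime of $EK$.

Partition $G$ according to the value of $(\lambda(\sigma\gamma_1),\dots,\lambda(\sigma\gamma_\nu))$. There are boundedly many parts, and each gives a set $\Sigma$ of points $(\tau_{\sigma\gamma_1},\dots,\tau_{\sigma\gamma_\nu})$ of $Y_1(M)^\nu$. A product of polynomials, one vanishing on each of these sets, vanishes on $\Sigma_0$. By Proposition \ref{degree}, one of the sets has $\omega(\Sigma)\gg\ell^{\delta n}$. Let $(\lambda_1,\dots,\lambda_\nu)$ be the corresponding value and put $g_{a,i}:=\chi(\gamma_a)f_{\lambda_a,i}$. Then \eqref{final} says that $p\in\mathcal B(\Sigma)$.

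As $n$ and $\chi$ vary, the data $(M,\nu,E,g_{a,i})$ run over a finite set. We may thus apply Theorem \ref{criterion} with uniform constants, with $\Delta=\ell^{2n}d_K$ and with a sufficiently small $\epsilon$. \end{proof}

\section{Proofs of Theorems \ref{main} and \ref{second} and a conjecture}

We now assemble the preceding results and indicate what remains open.

\subsection{Proof of Theorem \ref{main}}

The integer $u$ does not depend on $e$, and the complement of $\mathcal S_e$ has density at most $u/\varphi(\ell^{e+1})$. Choose $e$ so that this is at most $\varepsilon/2$. By Theorem \ref{tower}, there is an $n_0$ such that
\[ \sum_{n\geq n_0}\dens(\mathcal E_n\cap\mathcal S_e)\leq\varepsilon/2. \]
Hence any finite union of sets $\mathcal E_n$ with $n\geq n_0$ has upper density at most $\varepsilon$. Take the union over the conductors of the characters in $\mathfrak X$. For almost all split $p$ outside it we have $\mathcal L_\fP(\chi)\mathcal L_\fP(\chi^{-1})\neq0$ for all $\fP\,|\,p$ and all $\chi\in\mathfrak X$. Part (2) of Theorem \ref{known} completes the proof. \qed

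\subsection{Proof of Theorem \ref{second}}

Fix a prime $v\,|\,N$. We apply Theorem \ref{criterion} with
\[ \nu:=1,\qquad M:=Nv^3,\qquad E:=F,\qquad g_{1,i}(\tau):=v^{ir}f(v^i\tau)\quad(i=1,2,3). \]
These data depend only on $f$, and the three forms are linearly independent. Given $K$ and $c$, let $\mathfrak v$ be the prime divisor of $\fN$ above $v$. Let $\Sigma\subset Y_1(M)$ be the set of the points $\tau_\sigma$ attached to $\fM=\fN\mathfrak v^3$ by Lemma \ref{lattice}. By \eqref{equivariance},
\[ \Theta g_{1,i}(\tau_\sigma)=H_\fP\big(\sigma[\mathfrak v]^{-i}\big). \]
Part (1) of Theorem \ref{known} and Lemma \ref{conjugates} show that almost every split $p$ with $z_{f,c}=0$ for some $\fP\,|\,p$ lies in $\mathcal B(\Sigma)$. Here $\Delta=c^2d_K$, and $\omega(\Sigma)=|\cG_c|\gg\Delta^{1/3}$ by Siegel's theorem. The result follows from Theorem \ref{criterion} with a sufficiently small $\epsilon$. \qed

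\subsection{A conjecture}

The density bound in Theorem \ref{criterion} is governed by the number of CM points that take part in the relations, and for a fixed character this number is finite. For this reason our method gives neither density zero nor any information on the trivial character. It also does not show that $L'(f,\chi,r)\neq0$. We expect the following to be true.

\begin{conjecture} \label{conj}
Let $K$ be a Heegner field and let $\chi$ be a ring class character of conductor prime to $N$ with $L'(f,\chi,r)\neq0$. Then the conclusions of Theorem \ref{main} hold for $\chi$ at all split primes outside a set of density zero.
\end{conjecture}

Theorem \ref{main} proves this with density $\varepsilon$ in place of density zero, and with no analytic hypothesis, for all but finitely many $\chi$ of $\ell$-power conductor.

\end{document}
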